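\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\iv}{^{-1}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Alt}{\mathrm{Alt}_5}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title{Subgroups of finitely presented simple groups with solvable conjugacy problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a countable group with solvable power problem is a subgroup of a $2$-generated finitely presented \emph{simple} group whose conjugacy and power problems are solvable.
\end{abstract}

\section{Introduction}

A countable group is always given with an enumerated set of generators. Its \emph{power problem} is solvable if, for given $u,v$, one can compute the set $\{n\in\Z: u^n=v\}$, which is empty or has the form $a+b\Z$. This is equivalent to the definition in \cite{OS2}. A solution of the power problem includes solutions of the word and order problems, and it passes to finitely generated subgroups. An embedding $G\le S$ is \emph{Frattini} if elements of $G$ that are conjugate in $S$ are already conjugate in $G$.

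Collins asked whether solvability of the word problem suffices to embed a torsion-free group into a group with solvable conjugacy problem. Olshanskii and Sapir \cite[Theorem 1]{OS2} proved that a countable group with solvable power problem embeds into a $2$-generated finitely presented group with solvable conjugacy and power problems. Darbinyan \cite{Dar} later answered Collins' question itself in the negative.

In another direction, Boone and Higman \cite{BH} asked whether every finitely generated group with solvable word problem embeds into a finitely presented simple group. This was recently proved in \cite{OA}. The simple groups obtained there are twisted Brin--Thompson groups. They contain the group $2V$, in which one cannot decide whether an element has finite order \cite{BB}. So their power problem is unsolvable, whatever group is embedded. We show that simplicity is compatible with all the conclusions of \cite[Theorem 1]{OS2}.

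\begin{theorem}\label{th1}
A countable group with solvable power problem embeds into a $2$-generated finitely presented simple group with solvable conjugacy and power problems.
\end{theorem}

\begin{remark}
For finitely generated groups the hypothesis of Theorem \ref{th1} is also necessary. By \cite{Dar} it cannot be weakened to solvability of the word problem, even if one asks only for a solvable conjugacy problem in the larger group.
\end{remark}

If the conjugacy problem is solvable from the start, the embedding can be made to respect conjugacy.

\begin{theorem}\label{th2}
A finitely generated group has solvable conjugacy and power problems if and only if it is Frattini embedded into a $2$-generated finitely presented simple group in which both problems are solvable.
\end{theorem}

\begin{remark}
We do not know whether a group with solvable conjugacy problem but unsolvable power problem always embeds into a finitely presented simple group with solvable conjugacy problem. Our method cannot give this. Our simple groups contain wreath products, and their conjugacy problem encodes the power problem of the embedded group.
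\end{remark}

The proof has two parts. We first embed the given group into a small cancellation group that acts highly transitively with finitely generated point stabilizers. The idea of obtaining a two-transitive action from the mapping torus of a self-embedding, built by the recursion theorem, appears in \cite{OA}, where it is carried out with monoids and algebras. Here it is combined with Higman's rope trick \cite{Hig} and the Rips construction \cite{Rips}, so that the algorithm is encoded in the stabilizer while conjugacy in the group stays under control.

In the second part we turn this action into a simple group acting on a tree. We use a group isomorphic to its own wreath product, in the manner of P.~Neumann \cite{Neu}. Finite presentability comes from contraction, as in \cite{Gri,Nek}, and simplicity comes from the argument of Tits \cite{Tits} (see also \cite{LB}). The algorithms adapt Matthews' conjugacy criterion \cite{Mat} and the orbit signalizers of \cite{BBSZ}. No result of \cite{OA} is used.

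\section{Proofs}

Until the end of the paper, $G$ is a finitely presented group with solvable conjugacy and power problems.

The \emph{orbit problem} for an action is to compute the set $\{n\in\Z:g^nx=y\}$ from $g,x,y$. We call an action \emph{explicitly free} if it is free and, given $x,y$, one can decide whether $gx=y$ for some $g$ and find this $g$.

We use the following standard facts about amalgams and HNN extensions. If the word problem in the vertex groups and membership in the edge groups are decidable, one can compute reduced forms, fixed vertices and axes, and solvability of the power problem passes from the vertex groups to the whole group. If a word represents an elliptic element, then some cyclic shift of it represents an element of a vertex group.

\subsection{Two auxiliary groups}

\begin{lemma}\label{rope}
There is a torsion-free hyperbolic group $H$ with the following property. For every program enumerating the relators of a group $K=\la x_1,\dots,x_m\mid r_1,r_2,\dots\ra$, there are a subgroup $M\le H$ and a homomorphism $\pi\colon M\to K$ such that the following hold, uniformly in $m$ and the program.

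(1) One can decide whether $h\in H$ lies in $M$ and, if so, compute a word of length at most $|h|/10$ representing $\pi(h)$.

(2) The HNN extension
$$R=\la H\times K,\sigma\mid \sigma(h,1)\sigma\iv=(h,\pi(h)),\ h\in M\ra$$
is generated by $H$ and $\sigma$. One can compute a finite presentation of $R$ on these generators, and words representing the $x_j$.
\end{lemma}

\begin{proof}
Let $r_i$ be the relator printed at step $i$, or the empty word if there is none. Put $b_i=a^iba^{-i}$ and
$$M_0=\la x_1,\dots,x_m,a,b,\tau\mid \tau b_i\tau\iv=r_ib_i,\ i\ge1\ra .$$
This is an HNN extension of a free group. Membership in the associated subgroups is decided by erasing the $x_j$ and checking the only candidate. So the word problem in $M_0$ is solvable, uniformly in the program. Killing $a,b,\tau$ maps $M_0$ onto $K$.

Take a copy $M_0^{(k)}$ of $M_0$ for every program and every $k\ge1$. List the generators of all copies as $g_1,g_2,\dots$, and put $k_i=k$ if $g_i$ comes from $M_0^{(k)}$. Form the free product of all copies and $F(y,z,y',z')$. Let $M^*$ be its HNN extension given by
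$$\theta\,(y^iz^{k_i}y^{-i})\,\theta\iv=z_i'g_iz_i',\qquad z_i'=(y')^iz'(y')^{-i}.$$
The group $M^*$ is generated by $y,z,y',z',\theta$, and its word problem is solvable for the same reason as before.

Give $g_i$ weight $k_i$, give $z$ weight $1$, and give $y,y',z'$ weight $0$. A reduced word in the basis of either associated subgroup has weight equal to the sum of the corresponding $k_i$. So Britton reductions do not increase weight. Hence an element of $M_0^{(k)}$ of length $n$ in $M^*$ has length at most $n/k$ in $M_0^{(k)}$.

By \cite[Theorem 1.1]{BORS}, a finitely generated group with solvable word problem embeds without distortion into a finitely presented group with solvable word problem. So $M^*\le H_0$, with $|g|_{M^*}\le c|g|_{H_0}$ for some integer $c$. By \cite{Rips} there are a torsion-free hyperbolic group $H$ and an epimorphism $H\to H_0$ that has finitely generated kernel and takes generators to generators or to $1$.

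For a given program, let $M$ be the preimage of $M_0^{(10c)}$, and let $\pi$ be the composition $M\to M_0^{(10c)}\to K$. For (1), compare the image of $h$ in $H_0$ with all words of length at most $|h|/10$ in the generators of $M_0^{(10c)}$.

For (2), generate $M$ by lifts of the generators of $M_0^{(10c)}$ and by generators of the kernel. Take the relations of $H$, the relations $[H,x_j]=1$, and the relations $\sigma h\sigma\iv=h\pi(h)$ for the generators $h$ of $M$. They imply that $\pi$ takes every relation of $M$ to a valid relation among the $x_j$. A lift of $\tau b_i\tau\iv=r_ib_i$ holds in $M$ up to an element of the kernel, so they imply $r_i=1$. Thus they present $R$. Finally, $x_j=h\iv\sigma h\sigma\iv$, where $h$ is the lift of $x_j$.
\end{proof}

Let $\Pi=\Alt*\Alt$, and let $p,q$ be elements of order $5$ in the two factors. The subgroup $\la pq\ra$ is the stabilizer of its axis, and so it is malnormal in $\Pi$. Put $C=\Pi*\Pi*\Pi$, and let $b,c,d$ be the three copies of $pq$. Then $C$ is perfect and virtually free, and $F=\la b,c,d\ra$ is a malnormal free subgroup.

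We generate $C$ by the elements of its six finite factors. The \emph{weight} of an element of $C$ is the number of its syllables that lie in the finite factor containing the first letter of $d$. For $i\ge1$ and $0\le l\le i$, put $j=i^2+l$ and
$$s_j=bc\,bc^2\cdots bc^j,\qquad \varepsilon_{i,l}=s_j\,d^ic^jd^i\,s_j\iv .$$
The $\varepsilon_{i,l}$ are free generators of the subgroup they generate. In a reduced word in them, each letter $\varepsilon_{i,l}^{\pm1}$ contributes exactly $2i$ to the weight.

\begin{lemma}\label{mal}
Let $I$ be a decidable set of pairs $(i,l)$, and let $E=\la\varepsilon_{i,l}:(i,l)\in I\ra$. Membership in $E$ is decidable, uniformly in $I$. The group $E$ acts explicitly freely on $C/E\setminus\{E\}$; in particular, $E$ is malnormal. The orbit problem for $C$ on $C/E$ is solvable.
\end{lemma}

\begin{proof}
First consider $F$ in place of $C$. Let $\Theta$ be the ray labeled $bc\,bc^2\cdots$, with a loop labeled $d^ic^jd^i$ attached at the end of $s_j$ for each $(i,l)\in I$. This graph is folded and computable. The Schreier graph of $E$ is obtained from it by attaching trees, which settles membership.

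Each of the words $bc^jb$ and $(dc^jd)^{\pm1}$ can be read from at most one vertex of $\Theta$, and every infinite reduced path in $\Theta$ contains one of them. Therefore no infinite reduced word can be read in $\Theta$ from two different vertices. In particular, a nontrivial element of $F$ fixes at most one coset.

Let $x,y$ be vertices other than the base vertex, and add to $\Theta$ the segments joining them to $\Theta$. By K\"onig's lemma, only finitely many reduced words can be read in this graph both from $x$ and from the base vertex, and we can list them. An element of $E$ taking $x$ to $y$ must be on this list.

If a cyclically reduced word $k$ does not fix $x$, then the path labeled $kkk\cdots$ from $x$ cannot stay in $\Theta$ from some moment on. So at some step it moves away from $\Theta$ into a tree, and it never turns back. Applying this to $k^{\pm1}$ solves the orbit problem.

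Now pass to $C$. One can decide whether two cosets of finitely generated subgroups of $C$ intersect, by using Stallings graphs in a free subgroup of finite index. Since $F$ is malnormal, it therefore acts explicitly freely on $C/F\setminus\{F\}$. Likewise, for $k$ of infinite order, we can compute the solutions of $k^nxF=yF$. There is at most one unless $x\iv kx\in F$. In each case we are left with finitely many candidates or with the same problem inside $F$.
\end{proof}

\subsection{A highly transitive action}

Let $\cA$ consist of the generators of $G$, the generators of $H$, and the letters $\sigma,a_1,a_2$. For a word $w$ over $\cA$, let $\bar w$ be its copy in a new alphabet $\bar\cA$. A \emph{matching} is a pair of tuples $(v_0,\dots,v_k)$, $(v_0',\dots,v_k')$ of words over $\cA$ in which $v_0$ and $v_0'$ are empty.

We consider programs $e$ that print words over $\cA$ and matchings, at most one item per step. We count steps so that a matching printed at step $i$ has $k\le i$ and has entries of length at most $i$. Denote its entries by $v_{i,l},v'_{i,l}$. The set $I$ of pairs $(i,l)$ that occur is decidable, and we let $E\le C$ be the corresponding subgroup.

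Let $K=K_e$ be generated by $C$ and $\bar\cA$, subject to $\bar w=1$ for the printed words $w$ and to
$$\varepsilon_{i,l}=(\bar v'_{i,l})\iv\,\varepsilon_{i,0}\,\bar v_{i,l},\qquad (i,l)\in I .$$
Let $R$ be given by Lemma \ref{rope}, and put $Q=G\times R$. For $a\in\cA$, let $z_a$ be a word in the generators of $H$ and $\sigma$ that represents $\bar a\in K\le Q$.

Take the free product of $G$ and the infinite cyclic groups generated by $t$ and by the remaining letters of $\cA$. Let $\Gamma=\Gamma_e$ be its quotient by the following finitely many relators:
\begin{align}
&rW &&\text{for the defining relators $r$ of $Q$},\label{r1}\\
&a^{\pm1}a_ja^{\mp1}W,\quad a_jW &&\text{for } a\in\cA\setminus\{a_1,a_2\},\ j=1,2,\label{r2}\\
&tat\iv(z_aW)\iv &&\text{for } a\in\cA.\label{r3}
\end{align}
Each relator has its own word $W$, of the form $\prod_j a_1a_2^ja_1\iv a_2^{-j}$, where $j$ runs over an interval of positive integers. We choose these intervals disjoint and so long that the relators satisfy $C'(1/100)$ over the free product \cite[V.9]{LS}. No relator is a proper power or is conjugate to its inverse. All of this is computable from $e$.

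\begin{lemma}\label{sc}
The group $G$ embeds into $\Gamma$ as a malnormal subgroup with decidable membership. The word problem in $\Gamma$ is solvable uniformly in $e$. The conjugacy and power problems in $\Gamma$ are solvable. Given $\gamma\ne1$, one can either conjugate $\gamma$ into $G$ or compute a generator of its centralizer, which is then infinite cyclic.
\end{lemma}

\begin{proof}
By Greendlinger's lemma \cite[V.9]{LS}, a nonempty reduced word that is trivial in $\Gamma$ contains more than $0.97$ of a relator. So the free factors embed, and Dehn's algorithm decides the word problem and membership in a factor.

Suppose $cgc\iv=g'$, where $g,g'\ne1$ lie in a factor and $c$ does not. Choose $c$ shortest in its double coset. Then $c$ contains less than $0.6$ of any relator. So the large part of a relator found in $cgc\iv (g')\iv$ includes a subword $ugu\iv$, with $u$ longer than $0.3$ of that relator. But such a $u$ is a piece, a contradiction. Hence the factors are malnormal.

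The group $\Gamma$ is hyperbolic relative to the factors \cite[Section 1.1]{Osin}. By \cite{Bum}, its conjugacy problem is solvable, and one can decide whether an element is conjugate into a factor. Suppose $\gamma$ is not. Elements of finite order are conjugate into factors \cite[V.10]{LS}, so by malnormality the centralizer of $\gamma$ is torsion-free. By \cite[Section 1.2]{Osin}, this centralizer contains $\la\gamma\ra$ with finite index, and one can decide whether such an element $\gamma$ is a proper power. So the centralizer is cyclic, and a generator is found by extracting roots repeatedly.

The power problem for $\gamma$ now reduces to that in $G$ or in a cyclic group.
\end{proof}

Let $U=U_e=\la\cA\ra\le\Gamma$. By (\ref{r3}), $\phi(u)=tut\iv$ is an injective endomorphism of $U$. Let $\deg\colon\Gamma\to\Z$ be the exponent sum of $t$. Its kernel is $U_\infty=\bigcup_j t^{-j}Ut^j$.

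Call $e$ \emph{regular} if the words it prints are exactly those trivial in $U_e$, and each tuple of each printed matching has pairwise distinct entries in $U_e$. We assume for now that $e$ is regular. Regular programs will be found in Lemma \ref{fix}.

\begin{lemma}\label{rho}
Erasing $a_1,a_2$ defines an epimorphism $\rho\colon U\to Q$. Its kernel is $\la a_1,a_2\ra$ and is perfect. Moreover, $\rho\phi(u)=\bar u$ for $u\in U$.
\end{lemma}

\begin{proof}
Let $\tilde\rho$ be the erasing map from words over $\cA$ to $Q$, and let $\tilde\phi$ be the substitution $a\mapsto z_aW$ from (\ref{r3}). Then $\tilde\rho\tilde\phi(w)=\bar w$. By regularity, $\tilde\rho\tilde\phi^h$ kills all words trivial in $U$ if $h\ge1$. For $h=0$ it kills the relators of $G$ and the relators (\ref{r1}) and (\ref{r2}).

The \emph{height} of a position in a word is the exponent sum of $t$ in the preceding prefix. Define the \emph{value} of a word with nonnegative heights as the product of the elements $\tilde\rho\tilde\phi^h(a)$ over its letters $a\in\cA^{\pm1}$, where $h$ is the height of $a$.

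Apply Dehn's algorithm to a word $w$ over $\cA$ that is trivial in $\Gamma$. Each replaced subword contains letters of the part $W$ of a relator, and these letters have the least height in that relator. So the heights stay nonnegative. The value does not change, by the first paragraph and, for (\ref{r3}), by the definition of $\tilde\phi$. Hence $\tilde\rho(w)=1$, and $\rho$ is well defined.

By (\ref{r2}), the subgroup $\la a_1,a_2\ra$ is perfect and normal in $U$. By (\ref{r1}), it is the kernel.
\end{proof}

Let $\bar U$ be a copy of $U$ on the letters $\bar\cA$. Let $L$ be the free product of $\bar U$ and the free group on letters $\lambda_i$, one for each printed matching. Put $\mu_{i,l}=(\bar v'_{i,l})\iv\lambda_i\bar v_{i,l}$.

Call a subgroup $P\le U$ \emph{admissible} if each tuple of each printed matching represents pairwise distinct cosets in $U/P$. The trivial subgroup is admissible. For admissible $P$, consider a product
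\begin{equation}\label{prod}
p_0\,\mu_{i_1,l_1}^{\pm1}\,p_1\cdots\mu_{i_r,l_r}^{\pm1}\,p_r,\qquad p_j\in\bar P,
\end{equation}
in which no trivial $p_j$ stands between mutually inverse factors. No letter $\lambda_i$ cancels in it. For example, a cancellation in $\mu_{i,l}\,p\,\mu_{i,l'}\iv$ means $\bar v_{i,l}p=\bar v_{i,l'}$, which forces $l=l'$ and $p=1$.

So the $\mu_{i,l}$ freely generate a subgroup, which we identify with $E$ by $\mu_{i,l}=\varepsilon_{i,l}$. Comparing presentations gives
$$K=L*_EC .$$
Put $P_L=\la\bar P,E\ra=\bar P*E$ and $P_K=\la\bar P,C\ra=P_L*_EC$. Then $P_K\cap L=P_L$ and $P_L\cap\bar U=\bar P$. We have the following test.

\medskip
$(*)$ An element of $K$ lies in $P_K$ if and only if all $L$-syllables of its reduced form lie in $P_L$. An element with normal form $u_0\lambda_{i_1}^{\pm1}u_1\cdots\lambda_{i_r}^{\pm1}u_r$ lies in $P_L$ if and only if, for some choice of $l_1,\dots,l_r$, the elements $p_j$ determined by comparison with (\ref{prod}) lie in $\bar P$. Each $p_j$ is $u_j$ multiplied on each side by at most one entry, or inverse of an entry, of the matching belonging to the adjacent $\lambda$.
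\medskip

Taking $P=1$, we can decide membership in $E$ within $L$. So reduced forms in $K$ are computable, and by Lemma \ref{rope}(1) so are reduced forms in $R$. These algorithms are uniform in $e$. Also, the power problem in $K$ is solvable.

The \emph{weight} of an element of $L$ is the sum of the numbers $2i$ over the letters $\lambda_i^{\pm1}$ in its normal form.

\begin{lemma}\label{len}
(1) If a word $w$ in the generators of $H$ and $\sigma$ represents $(h,k)\in H\times K$, then $k$ has length at most $|w|/10$.

(2) If a word of length $n$ in the generators of $K$ represents an element of $L$, then this element has weight at most $n$, and its $\bar U$-syllables have total length at most $n$.
\end{lemma}

\begin{proof}
(1) Cut $w$ at the moments when its path in the Bass--Serre tree is at the base vertex. The pieces are generators of $H$ and subwords representing $(m,1)$ or $(m,\pi(m))$ with $m\in M$. Here $m$ is the image of the subword under the retraction $R\to H$ that kills $K$ and $\sigma$. So $|m|$ is at most the length of the subword, and Lemma \ref{rope}(1) applies.

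(2) The weights on $L$ and $C$ are subadditive, agree on $E$, and are at most $1$ on generators. So reduction in the amalgam does not increase the total weight. This proves the first claim.

Now cut the word after each prefix that lies in $L$. The pieces are letters of $\bar\cA^{\pm1}$ and subwords representing elements of $E$. Such a subword of length $n'$ has weight at most $n'$. Each $\mu_{i,l}$ has weight $2i$ and contains at most $2i$ letters of $\bar\cA^{\pm1}$, so the subword contributes at most $n'$ such letters.
\end{proof}

\begin{lemma}\label{cert}
Given a word $w$ over $\cA$, one can compute, uniformly in the regular program $e$, a finite family $\cF(w)$ of finite sets of words of length at most $|w|/5$ with the following property. For every admissible $P$, we have $\rho(w)\in P_K$ if and only if all words in some member of $\cF(w)$ represent elements of $P$.
\end{lemma}

\begin{proof}
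If $\rho(w)\notin K$, let $\cF(w)$ be empty. Otherwise find a word of length $n\le|w|/10$ for $\rho(w)$ in the generators of $K$. Merging adjacent syllables gives a reduced form whose syllables are represented by subwords.

Apply $(*)$. Each simultaneous choice of the indices $l_j$ in all $L$-syllables gives one set of words $p_j$. By Lemma \ref{len}(2), we can write each $u_j$ with at most $n$ letters, and each $\lambda_i$ that occurs has $i\le n/2$. So $|p_j|\le 2n$.
\end{proof}

\begin{lemma}\label{fix}
There are a regular program $e$ and an admissible subgroup $P\le U_e$ with decidable membership such that:

(1) $P=\rho\iv(P_K)$ and $\phi\iv(P)=P$;

(2) $e$ prints every matching in which each tuple represents pairwise distinct cosets in $U/P$;

(3) $\la P,t\ra=\la\rho\iv(C),t\ra$.
\end{lemma}

\begin{proof}
Say that $w$ is \emph{accepted} if $w=1$ in $U_e$ or some member of $\cF(w)$ consists of accepted words. This describes a recursive procedure depending on $e$. If $e$ is regular, the procedure terminates on all inputs, because its recursive calls are on shorter words.

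For arbitrary $e$, let $f(e)$ be the following program. It prints all words trivial in $U_e$. In parallel it examines every matching. It first checks that each tuple has distinct entries in $U_e$. It then runs the procedure on all words $v_l\iv v_{l'}$ and $(v'_l)\iv v'_{l'}$ with $l\ne l'$, and prints the matching if all these runs end in rejection.

By Kleene's recursion theorem, some $e$ prints the same items as $f(e)$. This $e$ is regular, whether or not the runs terminate. Hence they all terminate, and $e$ prints exactly the matchings for which all those words are rejected.

Define an increasing chain of subgroups of $U$ by $P^0=1$ and $P^{j+1}=\rho\iv(P^j_K)$. We claim that all words representing elements of $P^j$ are accepted. This is true for $j=0$. If it is true for $j$, then $P^j$ is admissible, and Lemma \ref{cert} gives the claim for $j+1$.

Thus $P=\bigcup P^j$ is admissible and satisfies $P=\rho\iv(P_K)$, and all its words are accepted. Conversely, accepted words lie in $P$, by Lemma \ref{cert} and induction on length. This gives decidability and (2).

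By Lemma \ref{rho}, $\phi(u)\in P$ if and only if $\bar u\in P_K$, that is, if and only if $u\in P$. Finally, $P^{j+1}=\la\rho\iv(C),\phi(P^j)\ra$, which gives (3).
\end{proof}

Fix these $e$ and $P$. Put $\Lambda=\la P,t\ra$ and $X=\Gamma/\Lambda$, with base point $x_0$. By Lemma \ref{fix}(1), $\Lambda\cap U=P$. So $X$ is the increasing union of the sets $t^{-j}X_0$, where
$$X_0=Ux_0=U/P=Q/P_K .$$
Equality of points is decidable. The element $t$ acts on $X_0$ by $uP\mapsto\phi(u)P=\bar uP_K$. For $x\in X_0$, let $|x|$ be the least length of a word over $\cA$ taking $x_0$ to $x$.

\begin{lemma}\label{exp}
We have $|tx|\ge5|x|$ for all $x\in X_0$.
\end{lemma}

\begin{proof}
Let $x=uP$ with $u\notin P$, and let $wx_0=tx$. Then $\rho(w)\in\bar uP_K\subseteq K$ has length $n\le|w|/10$ in $K$. Its reduced form begins with a syllable in $\bar uP_L$, that is, with $\bar u$ times a product (\ref{prod}). The first $\bar U$-syllable of that element is $\bar up_0$, or $\bar up_0\bar v\iv$ with $v$ an entry of a matching. By Lemma \ref{len}(2), this syllable has length at most $n$, and $|v|\le n/2$. So $|x|\le|\bar up_0|\le2n$.
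\end{proof}

\begin{lemma}\label{orb}
(1) The $\bar U$-orbits $(g,h)\bar UP_K$, for $g\in G$ and $h\in H$, are effectively identified with $X_0$. They form a decidable proper subset of $Q/P_K$, and $\bar U$ acts explicitly freely on its complement.

(2) The orbit problem for $U$ on $X_0$ is solvable.
\end{lemma}

\begin{proof}
We examine the inclusions $\bar U/\bar P\subset L/P_L\subset K/P_K\subset R/P_K$ in turn.

1. Start from $\bar U/\bar P$ with the partial bijections $\lambda_i\colon\bar v_{i,l}\bar P\mapsto\bar v'_{i,l}\bar P$. Repeatedly attach a new free $\bar U$-orbit wherever some $\lambda_i^{\pm1}$ is undefined. By $(*)$, the resulting $L$-set is $L/P_L$. Each new point has a unique computable address $u_0\lambda_{i_1}^{\pm1}\cdots u_{r-1}\lambda_{i_r}^{\pm1}z$. Here $r\ge1$, the word is reduced, $z\in\bar U/\bar P$, and the last letter is undefined at $z$. So $\bar U$ acts explicitly freely on the new points.

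Let $k\in L$ be cyclically reduced and contain some $\lambda_i$. Follow the trajectory of a point under repeated application of the letters of $k$. Once a $\lambda$-step increases $r$, all later ones do. Until then the trajectory descends to $\bar U/\bar P$, where only finitely many $\lambda$-arrows are available to it. So it either repeats or escapes. This solves the orbit problem for $k$ on $L/P_L$.

2. Let $T_0$ be the subtree of the Bass--Serre tree of $K=L*_EC$ formed by the edges $pE$, $p\in P_K$. The points of $K/P_K$ correspond to the translates of $T_0$. Distinct translates share no edge and no $C$-vertex. Those containing the vertex $L$ form $L/P_L$.

The geodesic from $L$ to any other translate begins with two edges $kE$ and $kcE$, where $k\in L$ and $c\in C\setminus E$. They can be computed from a reduced form by $(*)$. By Lemma \ref{mal}, $L$ acts explicitly freely on such pairs of edges. Hence it acts explicitly freely on $K/P_K\setminus L/P_L$.

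Let $k\in K$ be hyperbolic. A translate not fixed by $k$ cannot contain both an edge and its image under $k$. So its projection to the axis is no longer than the translation length of $k$. This bounds $n$ in the equation $k^nx=y$.

Let $k\in C$ have infinite order. It fixes $T_0$. Any other translate determines the first edge $cE$ of the geodesic leading to it from the vertex $C$. Lemma \ref{mal} then leaves at most one candidate for $n$, unless $c\iv kc\in E$. In that case $k$ is conjugate to an element of $L$ of the kind treated in step 1, since a cyclically reduced word in the $\mu_{i,l}$ admits no cyclic cancellation of $\lambda$'s. For $k$ of finite order the orbit problem is a finite check.

3. The points of $R/P_K$ lie over the vertices of the Bass--Serre tree of $R$. Those over the base vertex form $H\times K/P_K$. The edges at that vertex are the cosets of $M\times1$ and of the graph of $\pi$. By Lemma \ref{rope}(1), $K$ acts explicitly freely on these edges, and hence on the points over all other vertices.

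For hyperbolic $q\in R$, distances in the tree bound $n$ in $q^nx=y$. For $q=(h,k)$ with $h\ne1$, apply the retraction $R\to H$, which kills $P_K$. The power problem in the torsion-free hyperbolic group $H$ then leaves at most one candidate.

4. Since $Q/P_K=G\times R/P_K$, and membership in $L$ and in $\bar U$ is decidable, steps 1--3 prove (1).

We prove (2) by induction on the length of a word $u$, the empty word being trivial. Let $\rho(u)=(g,q)$. The first coordinate is handled by the power problem in $G$. Reduce $q$ cyclically in $R$, then in $K$, then in $L$. On a part where the relevant subgroup acts explicitly freely, the orbit problem reduces to the power problem in $K$. So steps 1--3 finish the computation unless we arrive at an element $\bar u'\in\bar U$ acting on one of the orbits in (1).

The first two reductions are achieved by cyclic shifts of words, and the third does not increase the total length of the $\bar U$-syllables. So Lemma \ref{len} gives $|u'|\le|u|/10$. What remains is the orbit problem for the shorter word $u'$ on $X_0$.
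\end{proof}

\begin{lemma}\label{act}
(1) The group $\Lambda$ is finitely generated, and $\Lambda\cap U_\infty=[\Lambda,\Lambda]$.

(2) The set $X$ is infinite, and $U_\infty$ is $k$-transitive on it for every $k$.

(3) The group $\Gamma$ acts faithfully on $X$, with solvable orbit problem.

(4) The group $G$ acts explicitly freely on $X$.
\end{lemma}

\begin{proof}
(1) By Lemma \ref{rho}, $\rho\iv(C)$ is finitely generated and perfect. Apply Lemma \ref{fix}(3).

(2) The set $Q/P_K$ is clearly infinite. Given two tuples of distinct points, move both into $X_0$ by a power of $t$. Then move their first points to $x_0$ by elements of $U$. They now form a printed matching, say the $i$th. A preimage of $\lambda_i$ under $\rho$ takes the image under $t$ of the first tuple to that of the second. The resulting composition has degree $0$.

(3) After conjugating by a power of $t$ and possibly inverting, we may assume that $\gamma=ut^k$ with $u\in U$ and $k\ge0$, and that the given points lie in $X_0$.

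If $k=0$, use Lemma \ref{orb}(2). Moreover, if $u\ne1$, then $\phi(u)$ acts on $X_0$ as $\bar u$, and so it acts nontrivially by Lemma \ref{orb}(1).

If $k>0$, Lemma \ref{exp} gives $|\gamma x|>|x|$ whenever $|x|>|u|$. So $\gamma$ acts nontrivially, and each forward orbit either repeats or grows strictly from some recognizable moment on. Following the forward orbits of both given points solves the orbit problem.

(4) The action of $G$ on $t^{-j}X_0$ is that of $\phi^j(G)$ on $X_0$. For $j=0$, the group $G$ is a direct factor of $Q$, and the claim is clear. For $j>0$, it acts as the copy of $\phi^{j-1}(G)$ in $\bar U$. On the free part in Lemma \ref{orb}(1), we test the only candidate for membership in $t^{j-1}Gt^{1-j}$. On the other orbits we use induction on $j$.
\end{proof}

\begin{lemma}\label{mark}
Given $\gamma,\gamma'\in\Gamma$ and $x_1,\dots,x_k,y_1,\dots,y_k\in X$, where $k\ge0$, one can compute, as an empty set or a coset in $\Z^{k+1}$, the set of tuples $(m_1,\dots,m_k,\deg c)$ such that $c\in\Gamma$ satisfies
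$$c\gamma c\iv=\gamma',\qquad cx_l=(\gamma')^{m_l}y_l\quad(1\le l\le k).$$
\end{lemma}

\begin{proof}
By Lemma \ref{sc} we may assume $\gamma=\gamma'$. If $\gamma=1$, the set is empty or all of $\Z^{k+1}$, by Lemma \ref{act}(2).

Suppose the centralizer of $\gamma$ is $\la z\ra$, with $\gamma=z^r$. Then $c=z^n$, and the conditions $z^{n-rm_l}x_l=y_l$ are instances of the orbit problem.

Otherwise we may assume $1\ne\gamma\in G$. Then $c\in G$ and $\deg c=0$. If $k\ge1$, then $g=\gamma^{-m_1}c$ is the unique element of $G$ with $gx_1=y_1$, and we compute it by Lemma \ref{act}(4). It must commute with $\gamma$. The other conditions read $\gamma^{m_1-m_l}gx_l=y_l$, and are again instances of the orbit problem.
\end{proof}

We shall need a perfect point stabilizer, so we remove the quotient $\Z$. Let
$$\Delta=\Bigl\{(\gamma_1,\dots,\gamma_5)\in\Gamma^5:\sum\deg\gamma_i=0\Bigr\}\rtimes\Alt .$$
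This group acts faithfully and transitively on $\Omega=X^5$. Let $\Sigma$ be the stabilizer of $o=(x_0,\dots,x_0)$. The $\Sigma$-orbit of a point is determined by the number of its coordinates that equal $x_0$. So there are finitely many $\Sigma$-orbits, and all except $\{o\}$ are infinite.

\begin{lemma}\label{del}
(1) The group $\Delta$ is finitely presented, and $\Sigma$ is generated by finitely many subgroups $B_1,\dots,B_r$ isomorphic to $\Alt$.

(2) The stabilizers of any two distinct points generate $\Delta$.

(3) The power problem in $\Delta$ and the orbit problem on $\Omega$ are solvable.

(4) Given $\delta,\delta'\in\Delta$ and finitely many points $x_l,y_l\in\Omega$, one can decide whether some $c\in\Delta$ satisfies $c\delta c\iv=\delta'$ and $cx_l\in\la\delta'\ra y_l$ for all $l$.
\end{lemma}

\begin{proof}
(1) A subgroup of a direct product of finitely presented groups that surjects onto every pair of factors is finitely presented \cite[Theorem A]{BHMS}. This applies to $\Delta\cap\Gamma^5$.

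For a generator $s$ of $\Lambda$, let $s_{ij}$ have $s$ in coordinate $i$, $s\iv$ in coordinate $j$, and $1$ elsewhere. Since $[s_{12},s'_{13}]=([s,s'],1,1,1,1)$, the $s_{ij}$ generate a group containing $[\Lambda,\Lambda]^5$. By Lemma \ref{act}(1), that group is $\Sigma\cap\Gamma^5$. Each $s_{ij}$ is the commutator of $s_{ik}$ with an even permutation that takes $i$ to $j$ and fixes $k$. So finitely many conjugates of $\Alt$ generate $\Sigma$.

(2) We may assume that one of the points is $o$. In some coordinate, the group generated contains the stabilizers in $U_\infty$ of two distinct points. These generate $U_\infty$, by Lemma \ref{act}(2). So the group contains $\Sigma$ and the transitive subgroup $U_\infty^5$.

(3) Split the exponent into residue classes modulo $30$. Since $\delta^{30}\in\Gamma^5$, we can then work in each coordinate.

(4) Try all permutation parts of $c$, and all residues modulo $30$ of the exponents of $\delta'$. We are left with $c=(c_1,\dots,c_5)\in\Gamma^5$ and conditions $cx_l=(\delta')^{30q_l}y_l$, where $\delta$ and $\delta'$ must have the same permutation part.

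Consider a cycle of this permutation, of length $p$, containing the index $i$. Let $\gamma,\gamma'$ be the $i$th coordinates of $\delta^p,(\delta')^p$. On this cycle the equation $c\delta c\iv=\delta'$ says that $c_i\gamma c_i\iv=\gamma'$ and that $c_j=\alpha_jc_i\beta_j$, for certain computable $\alpha_j,\beta_j$. The $j$th coordinate of $(\delta')^p$ is $\alpha_j\gamma'\alpha_j\iv$. So the conditions on the points become
$$c_i(\beta_jx_{l,j})=(\gamma')^{30q_l/p}(\alpha_j\iv y_{l,j}).$$
By Lemma \ref{mark}, these conditions and $\sum\deg c_j=0$ amount to a system of linear Diophantine equations.
\end{proof}

\subsection{The simple group}

Put $Y=\Omega\setminus\{o\}$, and let $Y^*$ be the rooted tree of finite words over $Y$. The \emph{section} $g|_w$ of an automorphism $g$ is defined by $g(wu)=g(w)\,g|_w(u)$. The \emph{top} of $g$ is its action on the first level. Let $\Sigma$ act on $Y^*$ by changing the first letter only.

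Put $B=B_1\times\dots\times B_r$, with projections $\omega_i\colon B\to B_i\le\Sigma$. In each $\Sigma$-orbit of $Y$ choose points $y,z_1,\dots,z_r$. Let $Z$ be the finite set of all chosen points. We choose them so that all their coordinates other than $x_0$ are pairwise distinct. Define a faithful action of $B$ on $Y^*$ recursively. An element $b$ has trivial top, section $b$ at each chosen $y$, section $\omega_i(b)$ at each chosen $z_i$, and trivial sections elsewhere on the first level. Let
$$D=\la\Sigma,B\ra,\qquad \cN=B\cup B_1\cup\dots\cup B_r .$$
The group $D$ is perfect and is generated by finitely many elements of order $5$. The set $\cN$ is finite and closed under taking sections. All wreath products below are restricted.

If a vertex $w$ has finite period $m$ under $g$, call $g^m|_w$ the \emph{return} of $g$ at $w$. Let $\cO(g)$ consist of $1$ and all returns of $g$.

\begin{lemma}\label{D}
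(1) We have $D=D\wr_Y\Sigma$.

(2) Let $g$ be a product of elements of $\Sigma$ and $\ell$ elements of $B$. Then each first-level section of $g$ is a product of at most $\ell$ elements of $\cN$, and can be written with at most $\lceil\ell/2\rceil$ elements of $B$. Consequently, the word problem in $D$ is solvable, and one can compute a level on which all sections of $g$ lie in $\cN$.

(3) For $g\in D$, the set $\cO(g)$ is finite and computable.
\end{lemma}

\begin{proof}
(1) Let $z\in Z$. By Lemma \ref{act}(2), some $\delta\in\Sigma$ fixes $z$ and satisfies $\delta Z\cap Z=\{z\}$. The only nontrivial first-level section of $[b,\delta b'\delta\iv]$ is $[b|_z,b'|_z]$. Since $B$ is perfect, $D$ contains a copy of $B$ supported below each chosen $y$, and a copy of $B_i$ supported below each chosen $z_i$. Conjugating by $\Sigma$ gives a copy of $D$ below every point of $Y$. The opposite inclusion is clear.

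(2) Each factor from $B$ contributes one element of $\cN$ to the section, and the factors from $\Sigma$ contribute nothing. Now multiply out adjacent elements of $B$. Only finitely many first-level sections are nontrivial. Iterating, we reach $\ell\le1$, and on the next level we reach $\cN$.

(3) A finite orbit of $g$ on $Y$ lies in one $\Sigma$-orbit. So each of the $\ell$ factors from $B$ contributes to the corresponding return at most one element of $B$ and at most $r$ elements of $\bigcup B_i$. The return at $wy$ is a first-level return of the return at $w$. By induction, every return below the root is a product of at most $(r+1)\ell$ elements of $\cN$, at most $\ell$ of which lie in $B$. The first-level returns are computable by Lemma \ref{del}(3), so we can iterate until no new element appears.
\end{proof}

Let $T$ be the tree whose vertices are the empty word, called the root, and the words in $\Omega Y^*$. The group $A=D\wr_\Omega\Delta$ acts faithfully on $T$. For $g\in A$ the set $\cO(g)$ is again finite and computable.

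The \emph{base edge} joins the root to $o$. It divides $T$ into the half-trees $Y^*$ and $oY^*$. Let $s$ be the involution interchanging $w$ and $ow$ for $w\in Y^*$. Put $\tilde S=\la A,s\ra$, and let $S$ be the subgroup of index $2$ that preserves the bipartition of $T$.

The group $A$ is transitive on the edges at the root. By Lemma \ref{D}(1), the stabilizer in $A$ of the base edge is $D\times D$, with one factor acting on each half-tree, and $s$ interchanges the factors. So the natural map from the Bass--Serre tree of
$$A*_{D\times D}\bigl((D\times D)\rtimes\la s\ra\bigr)$$
to the subdivision of $T$ is locally bijective, and hence is an isomorphism. It follows that this amalgam is $\tilde S$, that $A$ is the full stabilizer of the root, and that $S=\la A,sAs\ra$. Reduced forms in $\tilde S$ are computable.

For every half-tree $\cT$, the elements of $\tilde S$ supported on $\cT$ form a conjugate $D_\cT$ of $D$. An automorphism of $T$ that agrees with an element of $\tilde S$ on each side of an edge therefore lies in $\tilde S$. For a vertex $w$ other than the root, the map $Y^*\to wY^*$, $u\mapsto wu$, is the restriction of an element of $\tilde S$. Indeed, it is a composition of maps $\delta s$ with $\delta\in\Delta$.

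\begin{lemma}\label{fp}
The group $S$ is finitely presented.
\end{lemma}

\begin{proof}
It suffices to present $\tilde S$. Take the free product of $\Delta$, $B$ and $\la s\mid s^2\ra$, and write $\hat D=\la\Sigma,B\ra$. For $y\in\Omega$ choose $\delta_y\in\Delta$ with $\delta_yo=y$, where $\delta_o=1$. For $g\in\hat D$ put $g_y=\delta_ysgs\delta_y\iv$. Impose the following relations, all of which hold in $\tilde S$:

(a) $[g,g'_o]=1$, for $g,g'$ in a finite generating set of $\hat D$;

(b) $b=\prod_{z\in Z}(b|_z)_z$, for $b\in B$;

(c) for each of these generators $g$ and each $z\in Z$, one relation expressing $g_z$ as a word in $\Sigma$ and $B$.

\noindent
The relations (c) exist by Lemma \ref{D}(1). Let $\hat S$ be the resulting finitely presented group.

By (a), $\Sigma$ centralizes $\hat D_o$, so $\delta g_y\delta\iv=g_{\delta y}$ for $\delta\in\Delta$. By (c), $\hat D_y\le\hat D$ for all $y\in Y$. So by (a) and transitivity, the subgroups $\hat D_y$, $y\in\Omega$, commute pairwise. By (b), every word in $\Sigma$ and $B$ now equals in $\hat S$ its formal decomposition into top and first-level sections.

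We claim that a word trivial in $D$ is trivial in $\hat S$. Use induction on the number $\ell$ of its letters from $B$. The case $\ell\le1$ is immediate. If $\ell\ge2$, the top is trivial, and the sections are trivial in $D$ and have at most $\lceil\ell/2\rceil<\ell$ letters from $B$. This proves the claim.

Thus $\hat D\cong D$ and $\la\Delta,\hat D_o\ra\cong A$. The edge stabilizer in this copy of $A$ is $\hat D\times\hat D_o$, and $s$ interchanges its factors. So $\hat S$ is a quotient of the amalgam above, compatibly with the map $\hat S\to\tilde S$. Hence $\hat S=\tilde S$.
\end{proof}

\begin{lemma}\label{simple}
The group $S$ is simple and $2$-generated.
\end{lemma}

\begin{proof}
Cut $T$ at an edge incident to a vertex $v$, and take the half-tree containing $v$. By Lemma \ref{del}(2), the groups $D_\cT$ obtained from two different edges at $v$ generate the stabilizer of $v$. The stabilizers of two adjacent vertices generate $S$.

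A nontrivial element $n$ of a normal subgroup moves some half-tree $\cT$ off itself. The commutators $[[f,n],f']$ with $f,f'\in D_\cT$ show that the normal subgroup contains $[D_\cT,D_\cT]=D_\cT$. Every half-tree is an $S$-translate of one contained in $\cT$. So the normal subgroup is $S$.

Let $h\in S$ be hyperbolic, and let $v$ be a vertex of its axis. The group $\Sigma$ fixes no point of $Y$, and it is generated by elements of order $2$ and also by elements of order $3$. So there is an involution $g_2\in S$ that fixes $v$, is trivial on the half-tree behind $v$, and takes the half-tree ahead of $v$ to a half-tree $\cT$ hanging off the axis.

Let $f_1,\dots,f_m$ be generators of $D_\cT$ of order $5$, and put $g_5=\prod_ih^{-2^i}f_ih^{2^i}$. Choose a vertex $v'$ of the axis behind the support of $g_5$. Let $g_3$ be an element of order $3$ that fixes $v'$, is trivial on the half-tree ahead of $v'$, and moves the half-tree behind $v'$ off the axis. The elements $g_2,g_3,g_5$ have disjoint supports and coprime orders. So $S_0=\la h,g_2g_3g_5\ra$ contains all three.

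For $i\ne j$, the supports of $h^{2^i}g_5h^{-2^i}$ and $h^{2^j}g_5h^{-2^j}$ meet only in $\cT$, so their commutator is $[f_i,f_j]$. These conjugates of $g_5$ act on $\cT$ as the generators of $D_\cT$. Hence $S_0$ contains $[D_\cT,D_\cT]=D_\cT$.

Conjugating by $g_2$ and by powers of $h$, we obtain the groups of all half-trees ahead of vertices of the axis. These include the groups of all half-trees hanging off the axis. Conjugating by $g_3\iv$ and by powers of $h$, we also obtain the groups of all half-trees behind vertices of the axis. By the first paragraph, $S_0=S$.
\end{proof}

\begin{lemma}\label{cp}
The conjugacy problem in $S$ is solvable.
\end{lemma}

\begin{proof}
1. We begin with $D$ and $A$. Let $g$ have top $\delta$. The \emph{total} of an infinite $\delta$-orbit is the product of the sections of $g$ along it, in the order in which they are applied. Call an orbit \emph{essential} if it is finite with nontrivial returns or infinite with nontrivial total. There are finitely many essential orbits, and they can be computed.

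Conjugation by an element $f$ of the base group replaces $g|_x$ by $f|_{\delta x}\,g|_x\,(f|_x)\iv$. This gives the usual criterion. Elements $g,g'$ with tops $\delta,\delta'$ are conjugate if and only if some element of the top group conjugates $\delta$ to $\delta'$ and matches the essential orbits bijectively, in such a way that finite orbits have conjugate returns and infinite orbits have equal totals. Once conjugacy of the returns is known, Lemma \ref{del}(4) decides this condition. For $D$ we add $o$ to the marked points, so that the conjugator lies in $\Sigma$.

For $g,g'\in D$, let $\approx$ be the least relation between the finite sets $\cO(g)$ and $\cO(g')$ with the following two properties. It contains all pairs conjugate by an element of $\cN$. It contains every pair that satisfies the criterion with $\approx$ in place of conjugacy, for the returns at some points of the matched orbits.

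This relation is computable, and it implies conjugacy. Conversely, if $f$ conjugates $u$ to $u'$, then $f|_y$ conjugates the return of $u$ at $y$ to that of $u'$ at $f(y)$. So induction on the level where the sections of $f$ lie in $\cN$ gives $u\approx u'$. Thus conjugacy is decidable in $D$, and hence in $A$.

2. From now on we conjugate the given elements $g,g'\in S$ freely in $\tilde S$, and look for a conjugator in a prescribed coset of $S$.

Let $g,g'$ be elliptic and nontrivial. We may assume that both lie in $A$ and that $g'$ has nontrivial top. Suppose $fg'f\iv=g$. Choose $f$ in the prescribed coset so that the distance $k$ from the root to its image $v$ under $f$ is minimal. We claim that $k\le2|\cO(g)||\cO(g')|$.

Let $e_1,\dots,e_k$ be the path from the root to $v$. It is fixed by $g$. Let $e'_j$ be the reverse of $f\iv e_j$. Then $e'_k,\dots,e'_1$ is a path from the root fixed by $g'$. Write $\cT(e)$ for the half-tree into which an edge $e$ points. The sections of $g$ on $\cT(e_j)$ and of $g'$ on $\cT(e'_j)$ lie in $\cO(g)$ and $\cO(g')$.

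If the claim fails, both sections coincide for some indices $i<j$ of the same parity. Then the prefix replacements $\kappa\colon\cT(e_j)\to\cT(e_i)$ and $\kappa'\colon\cT(e'_j)\to\cT(e'_i)$ commute with $g$ and $g'$ respectively. Define $f'$ as $f\kappa'$ on $\cT(e'_j)$ and as $\kappa f$ on its complement. Then $f'\in\tilde S$ conjugates $g'$ to $g$ and moves the root by $k-(j-i)$. So it lies in the same coset as $f$, contrary to minimality.

The element $g$ acts nontrivially on the neighbors of $v$, so $g|_v\ne1$. Only finitely many such vertices lie within the bound, and we can list them. For each fixed vertex on the list whose distance from the root has the prescribed parity, the question reduces to conjugacy in $A$.

3. Let $g,g'$ be hyperbolic. We may assume that both axes contain the base edge and have their attracting ends in $Y^*$. After multiplying a conjugator by a power of $g'$, there are finitely many possibilities for the image of the base edge. So it suffices to decide whether $fgf\iv=g'$ for some $f=(f_+,f_-)\in D\times D$, where $f_+$ acts on $Y^*$.

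For $u\in Y^*$ and $m\ge1$, write $g^m(u)=p_m\,d_m(u)$ with $p_m\in Y^*$ and $d_m\in D$. The vertices $p_m$ lie on a ray, and $d_{m+1}=d_1|_{p_m}\,d_m$. Compute $m_0$ such that $d_1|_{p_{m_0}}\in\cN$. Further along the ray, the sections of $d_1$ form a constant sequence in $B$, possibly followed by one element of $\bigcup B_i$ and then by trivial elements. Hence, for all $m\ge m_0$, the element $d_m$ lies in the finite set $\cN Bd_{m_0}$. The same holds for the elements $d'_m$ defined from $g'$.

The equation $fg^m=(g')^mf$ gives $f_+=(d'_m)\iv\,f_+|_{p_m}\,d_m$, and $f_+|_{p_m}\in\cN$ for large $m$. So $f_+$ belongs to a computable finite set. The same argument applied to $g\iv$ and $(g')\iv$ handles $f_-$. It remains to test finitely many pairs.
\end{proof}

\begin{lemma}\label{pp}
The power problem in $S$ is solvable.
\end{lemma}

\begin{proof}
Consider the equation $g^n=g'$. If $g$ is hyperbolic, translation lengths determine $|n|$. Otherwise we may assume $g,g'\in A$. At least one of the following holds:

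(a) $g$ has finite order;

(b) the return $u$ of $g$ at some vertex $w$ has top of infinite order;

(c) the return $u\in D$ of $g$ at some vertex $w$ satisfies $u^k|_p=u$, for a vertex $p$ of period $k>1$ under $u$.

\noindent
Indeed, if (b) fails, then all vertices are periodic, and passing from a vertex to a child multiplies the period by a bounded factor, since $\cO(g)$ is finite. If the periods are bounded, we get (a). If not, some return repeats along a path on which the period increases, and we get (c).

Search for witnesses of (a), (b) and (c) simultaneously. In case (a) the problem is a finite check.

In the other cases let $m$ be the period of $w$. If there is a solution, the vertex $g'(w)$ determines $n_0\in[0,m)$ with $n=n_0+mq$, and then $u^q=(g^{-n_0}g')|_w=:u_0$. In case (b), the power problem in $\Delta$ leaves at most one candidate for $q$.

In case (c), the element $u$ has infinite order, because $pp\cdots p$ ($j$ times) has period $k^j$. Given $u_j$, find $r_j\in[0,k)$ with $u_j(p)=u^{r_j}(p)$, and put $u_{j+1}=(u^{-r_j}u_j)|_p$. If there is no such $r_j$, there is no solution.

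Let $u$ and $u_j$ be written with $\ell$ and $\ell_j$ letters from $B$. By Lemma \ref{D}(2), we may take $\ell_{j+1}\le\lceil(k\ell+\ell_j)/2\rceil$, and $u_{j+1}$ is a product of at most $k\ell+\ell_j$ elements of $\cN$. So the $u_j$ range over a finite set, and we eventually find $i<j$ with $u_i=u_j$.

If $q$ is a solution, then $u_j=u^{q_j}$, where $q_0=q$ and $q_{j+1}=\lfloor q_j/k\rfloor$. Thus $q_i=q_j$. This forces $q_i\in\{0,-1\}$, and so $|q|\le k^i$. It remains to test these values.
\end{proof}

\noindent\emph{Proof of Theorem \ref{th1}.}
By \cite[Theorem 1]{OS2}, the given group embeds into a finitely presented group $G$ with solvable conjugacy and power problems. By Lemma \ref{sc}, $G\le\Gamma$. Since $G$ has degree $0$, it embeds diagonally into $\Delta\le A\le S$. By Lemmas \ref{fp}--\ref{pp}, the group $S$ is finitely presented, simple and $2$-generated, and its conjugacy and power problems are solvable. \qed

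\medskip
\noindent\emph{Proof of Theorem \ref{th2}.}
Both problems pass to finitely generated Frattini embedded subgroups. Conversely, take a finitely generated group in which both are solvable. The construction of \cite[Theorem 1.1]{OS1} gives a Frattini embedding of it into a finitely presented group $G$ with solvable conjugacy problem. The proof of \cite[Lemma 12]{OS2} shows that this $G$ can be taken to have solvable power problem.

It remains to check that $G\le S$ is Frattini. By Lemma \ref{act}(4), a nontrivial element of $G$ fixes only the root of $T$. So an element of $S$ that conjugates it into $G$ lies in $A$. Projecting to $\Delta$ and taking one coordinate gives a conjugator in $\Gamma$. This conjugator lies in $G$, because $G$ is malnormal in $\Gamma$. \qed

\end{document}
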